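\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\title{The Resident's View in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{utheorem}{Theorem}
\newtheorem*{ulemma}{Lemma}
\newtheorem*{ucorollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Cb}{\overline{\mathbb C}}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\begin{abstract}
Rees's Resident's View identifies the universal cover of a curve of quadratic rational maps with part of the universal cover of one punctured dynamical plane. We prove it for curves of rational maps of any degree with one free critical value, and for any finite invariant set of punctures. This includes the type IV case for quadratic maps. It follows that every component of a one-dimensional Epstein deformation space is a disc. We also compute the Euler characteristic of all these curves, and determine the asymptotics of transversality at their punctures. In dimension two the theorem fails: we find a connected deformation space whose first homology has infinite rank.
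\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that a one-dimensional parameter space of rational maps, cut out by critical orbit relations, can always be seen inside the dynamical plane of any one of its members.

The model for this is the work of Rees on the curve $V_n$ of quadratic rational maps with a critical point of period $n$. Remove from the dynamical plane the set $Z_m$ of $m$'th preimages of the critical cycle. Remove from $V_n$ the maps whose second critical value $v$ lies in $Z_m$, leaving a punctured surface $V_{n,m}$. When the parameter runs along a path in $V_{n,m}$, the point $v$ traces a path in $\Cb\setminus Z_m$. The \emph{Resident's View of Rational Maps Space} \cite{R2} says that this correspondence between paths loses no information, and preserves cyclic order on the circles at infinity of the two universal covers. It is the basis of the description in \cite{R3} of the type III hyperbolic components of $V_3$, those in which the second critical point is captured by the basin of the first.

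The proof belongs to a memoir of over four hundred pages, and is for degree two. Even in degree two it leaves out the type IV components, which have two attractive cycles. The need for an extension to these is pointed out in the last chapter of \cite{R3}.

Two later lines of work meet the same difficulty. Epstein \cite{E} attached a deformation space $\Def$ to any rational map with finitely many marked orbit relations, proved it smooth, and asked whether it is contractible. Hironaka and Koch \cite{HK}, and Firsova, Kahn and Selinger \cite{FKS}, found quadratic examples with infinitely many components. This leaves the topology of the components themselves, a question raised in \cite{HK}. In the other direction, the Euler characteristics of periodic curves were found by Bonifant, Kiwi and Milnor \cite{BKM} for cubic polynomials, and by Kiwi \cite{Ki} for $V_n$. Both computations depend on the order of a natural $1$-form at the punctures. Kiwi obtains this order from a detailed study of quadratic dynamics over Puiseux series, and asks how far such \emph{asymptotics of transversality} hold on general critical orbit relation curves.

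We shall see that these problems are closely related, and we solve them together. For every curve of this kind, in any degree, we prove the following.
\begin{itemize}
\item The circle at infinity of the dynamical plane maps monotonically and equivariantly onto that of the curve. So the fundamental group of the curve injects into the mapping class group, and all components of one-dimensional deformation spaces are discs.
\item The order of the natural $1$-form at a puncture is given by the distance from $v$ to the other marked points. This yields a formula for the Euler characteristic.
\item Provided that they have a puncture of the simplest kind, different components of $\Def$ occupy non-overlapping convex regions in the universal cover of the dynamical plane. Moreover, every path in such a region from $v$ to a suitable marked point is realised by a critically finite rational map. In $V_n$ this describes the type IV centres as well as those of type III.
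\end{itemize}
Dimension one is essential. We give a two-dimensional deformation space of quadratic maps which is connected and not simply connected.

The main proof does not classify the degenerations at the punctures. It sets two inequalities against each other. The first is analytic: because the derivative of Thurston's pullback map is bounded, the Euler number of a certain circle action is at least $|\chi|$, where $\chi$ is the Euler characteristic of the curve. The second is the Milnor--Wood inequality \cite{Mi,W}, which says that it is at most $|\chi|$. So the action is maximal, and maximal actions are semiconjugate to Fuchsian ones. This last principle is due to Matsumoto \cite{Ma}, and to Burger, Iozzi and Wienhard \cite{BIW} for surfaces with boundary. The application of the Milnor--Wood inequality to sections of surface bundles goes back to Morita \cite{Mo}. We prove the versions that we need. The new point is that dynamics forces equality.

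We do not generalise everything in \cite{R2}. The Topographer's View, and the description of the boundary of the convex region by Levy cycles, are not treated here.

The paper is organised as follows. Section \ref{s2} contains the definitions, and ends with the statement of the Main Theorem. Section \ref{s3} proves the analytic inequality. Section \ref{s4} proves the topological one, and deduces the Resident's View. Section \ref{s5} deals with disjointness and with critically finite maps, and then returns to $V_n$. The two-dimensional example is in Section \ref{s6}, and some questions are in Section \ref{s7}.

\section{Parameter curves}\label{s2}

\subsection{The spaces}\label{2.1}

Fix $d\geq2$, a finite set $Z$ with at least three elements, a set $Y=Z\cup\{v\}$ with one more element, and a map $F:Z\to Y$. Name three elements of $Z$ as $0$, $1$, $\infty$, and the others as $z_1,\dots,z_N$. Let $M_Y$ be the space of injections $Y\to\Cb$ which fix $0$, $1$ and $\infty$, and define $M_Z$ similarly. We use the same letter for an element of $Y$ and for its position. So $v,z_1,\dots,z_N$ are coordinates on $M_Y$.

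Let $\mathcal H$ be the space of triples $(f,y,y')$ such that $y\in M_Y$, $y'\in M_Z$, and $f$ is a rational map of degree $d$ with all critical values in $y(Y)$ and with
$$f\circ y'=y\circ F.$$
This is a Hurwitz space. By Riemann's existence theorem it is a smooth algebraic variety, $f$ and $y'$ depend algebraically on the point, and $y:\mathcal H\to M_Y$ is a finite unbranched covering. See \cite{Ko,HK,RS}. We write $z_j'=y'(z_j)$. The dynamical systems in $\mathcal H$ form the closed subvariety
$$\mathcal V=\{z_j=z_j'\text{ for }1\leq j\leq N\}.$$
A point of $\mathcal V$ is \emph{exceptional} if $f$ is a flexible Latt\`es map with postcritical set contained in $Z$. A \emph{parameter curve} is a connected component $V$ of $\mathcal V$ with no exceptional points. We write $f_\lambda$ for the map at $\lambda\in V$.

In the main case, $F(Z)\subset Z$ and $v$ is a critical value. Then there are no exceptional points. All critical values except $v$ have finite orbits, and $Z$ is any finite invariant set containing them. It costs nothing to allow $v\in F(Z)$ as well.

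\subsection{Transversality}\label{2.2}

Let $Q(Y)$ be the space of meromorphic quadratic differentials on $\Cb$ whose poles are simple and lie in $Y$, with the norm $\|q\|=\int|q|$. This is the cotangent space of $M_Y$, where $q$ is identified with
$$(\Res_vq)\,dv+\sum_j(\Res_{z_j}q)\,dz_j.$$
Residues are those of $q/dx^2$, for the standard coordinate $x$ on $\C$. The subspace $Q(Z)$ is the kernel of $\Res_v$. The coderivative of the local map $y\mapsto y'$ is the pushforward $f_*$, which has norm at most $1$ \cite{DH}. So, at a point of $\mathcal V$, we have $d(z_j-z_j')=\nabla(dz_j)$, where
$$\nabla=I-f_*:Q(Z)\to Q(Y),\qquad\|\nabla\|\leq2.$$
The next lemma is due to Thurston and Epstein \cite{DH,E}.

\begin{ulemma}
At a point which is not exceptional, let $q\in Q(Z)$ be nonzero. Then $f^*q$ is not a positive multiple of $q$, and $\nabla q\neq0$.
\end{ulemma}

\begin{proof}
Suppose that $f^*q=cq$ with $c>0$. The positive integer $n(x)=2+\ord_xq$ satisfies $n(x)=\deg_x(f)\,n(f(x))$. So the zeros of $q$ form a finite backward invariant set. If nonempty, such a set contains a periodic critical point, and the identity cannot hold round its cycle. So $q$ has no zeros and has four poles. By the identity, the set of poles is forward invariant and contains the critical values. On the torus double branched over the poles, $q$ lifts to $dw^2$, and $f$ lifts to an affine map with real derivative $\pm\sqrt c$. So the point is exceptional.

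If $f_*q=q$, then $\|f_*q\|=\|q\|$. So the $d$ local summands of $f_*q$ have the same argument everywhere, and their ratios are positive constants. Hence $f^*q=f^*f_*q$ is a positive multiple of $q$, which we have excluded.
\end{proof}

So a parameter curve $V$ is a smooth algebraic curve, with cotangent space $Q(Y)/\nabla Q(Z)$. The map $V\to M_Y$ is a proper immersion. Some coordinate is therefore a nonconstant map $V\to\C\setminus\{0,1\}$. It follows that $V$ is a hyperbolic surface of finite area with a nonempty set $P$ of punctures. We write $\widetilde V$ for its universal cover and $\Gamma=\pi_1(V)$. The \emph{cusps} are the parabolic fixed points of $\Gamma$ in the circle $\partial\widetilde V$. The cusps over any one puncture are dense in this circle.

\subsection{Deformation spaces}\label{2.3}

Fix a base point of $V$, with map $f$. The Teichm\"uller space $T_Y$ is the universal cover of $M_Y$. The covering group is the pure mapping class group $\Mod(Y)$. The \emph{monodromy} of $V$ is the homomorphism
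$$\Gamma\to\pi_1(M_Y)=\Mod(Y).$$
Let $\pi:T_Y\to T_Z$ be the forgetful map, and let $\sigma:T_Y\to T_Z$ be pullback by $f$. Epstein's deformation space is
$$\Def=\{\tau\in T_Y:\sigma(\tau)=\pi(\tau)\}.$$
The same definition applies when $Y\setminus Z$ is larger. Outside the Latt\`es exception, the dimension is $\#(Y\setminus Z)$ \cite{E}. So our setting covers all the one-dimensional deformation spaces of Epstein's theorem.

The space $T_Y$ is also the universal cover of a component of $\mathcal H$, and $\Def$ is a union of components of the preimage of $\mathcal V$. No map in $\Def$ is exceptional. For otherwise $f$ would have its postcritical set in $Z$ and be Thurston equivalent to that map, and would be exceptional itself. So every component $\Omega$ of $\Def$ covers a parameter curve, and $\pi_1(\Omega)$ is the kernel of the monodromy of that curve. Compare \cite[Section 3]{HK}.

\subsection{Punctures and the form $\omega$}\label{2.4}

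There is a unique holomorphic $1$-form $\omega$ on $V$ such that any extension of it to $T\mathcal H|_V$ satisfies
\begin{equation}\label{omega}
\omega\wedge d(z_1-z_1')\wedge\dots\wedge d(z_N-z_N')=dv\wedge dz_1\wedge\dots\wedge dz_N.
\end{equation}
It has no zeros. It is large where the equations of $V$ are nearly dependent, so its order at a puncture measures transversality there.

For $p\in P$, define the integer
$$k_p=\max\{\ord_p(v-z):z\in Z,\ z\neq\infty\}.$$
Let $\delta$ be the Euclidean distance from $v$ to $Z\cap\C$. If $t$ is a local coordinate vanishing at $p$, then $\delta$ is comparable to $|t|^{k_p}$.

Since $V\to M_Y$ is proper, at each puncture two points of $Y$ have the same limit in $\Cb$. A puncture, or a cusp over it, is \emph{regular} if the points of $Z$ have distinct limits. In that case $v$ collides with exactly one point $z\in Z$, and we write $v\to z$.

A point $z\in Z$ is \emph{plain} if it is not a critical value and $F^{-1}(\{z,v\})$ has at most one element. This does not depend on $\lambda\in V$.

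\subsection{The circle of the dynamical plane}\label{2.5}

Let $D$ be the unit disc. For $y\in M_Y$, let $X_y=\Cb\setminus y(Z)$, and let $U_y:D\to X_y$ be the holomorphic universal covering with $U_y(0)=v$ and $U_y'(0)>0$. It depends continuously on $y$. At the base point we write $X$ for $X_y$ and $S$ for $\partial D$. A \emph{parabolic point over $z$} is a point of $S$ which is the end of a lift of a path from $v$ to $z\in Z$. So it is the same thing as a homotopy class of such paths.

A point $\tau\in T_Y$ over $y$ is represented by a quasiconformal homeomorphism $(X,v)\to(X_y,v)$. The lift which fixes $0$ extends to the circle. The extension depends only on $\tau$, and we write it as
$$\xi\mapsto\exp(2\pi i\,\theta(\tau,\xi)),\qquad\theta:T_Y\times S\to\mathbb R/\mathbb Z.$$
The function $\theta$ is continuous \cite{AB}, and each $\theta(\tau,\cdot)$ is an orientation-preserving homeomorphism. In the same way $\Mod(Y)$ acts on $S$, and
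$$\theta(g\tau,g\xi)=\theta(\tau,\xi)\qquad(g\in\Mod(Y)).$$
The kernel of $\Mod(Y)\to\Mod(Z)$ is $\pi_1(X,v)$, and it acts on $S$ by covering transformations. See \cite{FM} for these facts. The group $\Gamma$ acts on $S$ through the monodromy.

\subsection{The Main Theorem}\label{2.6}

\begin{maintheorem}
Let $V$ be a parameter curve, and let $\Omega$ be a component of $\Def$ covering $V$.
\begin{itemize}
\item[1.] There is a unique continuous monotone map of degree one
$$\Psi:S\to\partial\widetilde V$$
which commutes with the actions of $\Gamma$. The monodromy $\Gamma\to\Mod(Y)$ is injective, and $\Omega=\widetilde V$ is conformally a disc.

\item[2.] At each puncture $p$, the form $\omega$ is meromorphic, of order exactly $k_p-1$. In particular,
$$-\chi(V)=\sum_{p\in P}k_p.$$
\end{itemize}
Let $\Lambda(\Omega)$ be the set of points of $S$ near which $\Psi$ is not constant. Suppose now that $V$ has a regular puncture.
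\begin{itemize}
\item[3.] For each regular cusp $p$, the fibre $\Psi^{-1}(p)$ is a single parabolic point $\rho(p)$. These points are dense in $\Lambda(\Omega)$. If $\Omega'$ is another component of $\Def$ with a regular cusp, then $\Lambda(\Omega')$ lies in one fibre of $\Psi$. So the convex hulls of $\Lambda(\Omega)$ and $\Lambda(\Omega')$ have disjoint interiors.

\item[4.] Let $z\in Z$ be plain. Then $\rho$ is a bijection from the regular cusps with $v\to z$ onto the set of all parabolic points over $z$ in $\Lambda(\Omega)$. At each such cusp, $f_\lambda$ converges to a critically finite rational map of degree $d$.
\end{itemize}
\end{maintheorem}

The map $\rho$, the set $\Lambda(\Omega)$ and its convex hull correspond to $\rho$, $\partial_1$ and $D'$ in the account of the Resident's View in \cite[Chapter 4]{R3}.

\section{Counting at the punctures}\label{s3}

\subsection{A lower bound for $\omega$}\label{3.1}

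\begin{ulemma}
For $\lambda\in V$ and $q\in Q(Y)$, write the restriction of the cotangent vector $q$ to $V$ as $L(q)\,\omega$. Then
$$|L(q)|\leq\frac{5^{N+1}}{2\pi\delta}\,\|q\|.$$
\end{ulemma}

\begin{proof}
Let $R$ be the norm of the functional $\Res_v$ on $Q(Y)$. For $0<r<\delta$, the residue theorem gives
$$2\pi|\Res_vq|\leq\int_{|x-v|=r}|q/dx^2|\,|dx|.$$
Integrating over $r$, we obtain $R\leq1/(2\pi\delta)$.

Assume that $\|q\|=1$. Choose $q_0$ with $\|q_0\|=1$ and $\Res_vq_0=R$. Define an endomorphism $A$ of $Q(Y)$ by $Aq_0=q$, and $A=\nabla$ on $Q(Z)$. Any vector of norm at most $1$ has the form $aq_0+e$, with $|a|\leq1$, $e\in Q(Z)$ and $\|e\|\leq2$. So $\|A\|\leq5$, and $|\det A|\leq5^{N+1}$. Now
\begin{align*}
q\wedge\nabla(dz_1)\wedge\dots\wedge\nabla(dz_N)
&=(\det A)\,q_0\wedge dz_1\wedge\dots\wedge dz_N\\
&=R(\det A)\,dv\wedge dz_1\wedge\dots\wedge dz_N.
\end{align*}
Comparing with (\ref{omega}), we have $L(q)=R\det A$.
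\end{proof}

\subsection{The first inequality}\label{3.2}

\begin{ulemma}
The form $\omega$ is meromorphic at each $p\in P$, with $\ord_p\omega\leq k_p-1$. Hence
\begin{equation}\label{first}
-\chi(V)=\sum_{p\in P}(\ord_p\omega+1)\leq\sum_{p\in P}k_p.
\end{equation}
\end{ulemma}

\begin{proof}
Let $t$ be a local coordinate vanishing at $p$. Two points of $Y$ have the same limit at $p$, and at least two of $0$, $1$, $\infty$ are different from that limit. So some cross-ratio $u$ of four points of $Y$ has a zero at $p$, say of order $j\geq1$. Take the M\"obius coordinate $w$ in which the four points are $0$, $1$, $\infty$, $u$. Then the cotangent vector $du/u$ is
$$q=\frac{(u-1)\,dw^2}{w(w-1)(w-u)},$$
and $\|q\|=O(\log(1/|u|))=O(\log(1/|t|))$. Its restriction to $V$ is $(j+O(t))\,dt/t$.

Write $\omega=g(t)\,dt/t$. By \ref{3.1},
$$\left|\frac{t^{k_p}}{g(t)}\right|=O\left(\log\frac1{|t|}\right).$$
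The function $t^{k_p}/g$ is holomorphic on a punctured disc, so its singularity is removable. Thus $g$ is meromorphic, of order at most $k_p$. The equality in (\ref{first}) holds because $\omega$ has no zeros or poles in $V$.
\end{proof}

\subsection{A check on the numbers}\label{3.3}

The Main Theorem asserts equality in (\ref{first}). When $N=0$ we have $\omega=dv$, and this is the Riemann--Hurwitz formula for the covering $v:V\to\C\setminus\{0,1\}$. For a less trivial test, take the curve $V_{3,1}$ of \cite{R3}. Here
$$f_a(x)=\frac{(x-a)(x-1)}{x^2},\qquad Z=\left\{0,1,\infty,a,\frac a{a+1}\right\},\qquad v=-\frac{(a-1)^2}{4a}.$$
There are nine punctures, so $-\chi=7$. We have $k_p=1$ at the five roots of $(5a^2-2a+1)(a^3+3a^2-a+1)$, which are the type III centres. We have $k_p=2$ at $a=\pm1$, and $k_p=-1$ at $a=0$ and $a=\infty$. The sum is $5+4-2=7$.

\section{The Resident's View}\label{s4}

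We use the map $\widetilde V\to\Omega\subset T_Y$ to define $\theta(\lambda,\xi)$ for $\lambda\in\widetilde V$.

\subsection{A point of $S$ for each cusp}\label{4.1}

\begin{ulemma}
There is a $\Gamma$-equivariant map $\varphi$ from the set of cusps to $S$ with the following property. Let $\lambda$ move in a small horodisc at a cusp $p$, so that its projection goes once anticlockwise round the puncture. Then a continuous real lift of $\theta(\lambda,\varphi(p))$ increases by $k_p$.
\end{ulemma}

\begin{proof}
Fix a puncture $p$ with local coordinate $t$. Choose $z\in Z\setminus\{\infty\}$ with $\ord_p(v-z)=k_p$. In the coordinate $(x-v)/(z-v)$, the point $v$ is at $0$ and $z$ is at $1$. Because $k_p$ is maximal, every point of $Z$ has a limit in $\Cb\setminus\{0\}$ in this coordinate. Let $c:[0,1]\to\C$ be a regular parametrisation of a circle which starts and ends at $0$, encloses $1$, and avoids all these limits. For small $t\neq0$,
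$$c_t=v+(z-v)c$$
is a simple loop in $X_t$, based at $v$. It is not null-homotopic, since it separates $z$ from $\infty$.

Lift $c_t$ by $U_t$ to a path $\tilde c_t$ in $D$ starting at $0$. It ends at $A_t(0)$, for a nontrivial covering transformation $A_t$. Let $\xi_t\in\partial D$ be the attractive fixed point of $A_t$, or the only fixed point if $A_t$ is parabolic. All these objects are continuous and single-valued on the punctured $t$-disc. The local identifications of the surfaces $(X_t,v)$ preserve the based homotopy class of $c_t$. So, on each horodisc over the punctured disc, there is a fixed $\xi\in S$ with $\xi_t=\exp(2\pi i\,\theta(\lambda,\xi))$. We take this $\xi$ as the value of $\varphi$ at the cusp of the horodisc. This is equivariant.

It remains to find the winding number of $\xi_t$ about $0$. Consider the closed horodisc in $\overline D$ based at $\xi_t$ whose boundary passes through $0$. It contains $A_t(0)$, which is not $0$. So the Euclidean segment from $A_t(0)$ to $\xi_t$ misses $0$, and $\xi_t$ has the same winding number as $A_t(0)=\tilde c_t(1)$. Also, $\tilde c_t(s)\neq0$ for $0<s\leq1$. So the homotopy $\tilde c_t(s)/s$ shows that this is the winding number of
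$$\tilde c_t{}'(0)=\frac{(z-v)\,c'(0)}{U_t'(0)}.$$
Since $U_t'(0)>0$, this number is $k_p$.
\end{proof}

\subsection{The second inequality}\label{4.2}

Choose an ideal triangulation of $V$. It has $-2\chi(V)$ triangles. Its lift to $\widetilde V$ has every cusp as a vertex. For a triangle $T$, take a lift with vertices $p$, $q$, $r$ in anticlockwise order. Put $\varepsilon(T)=1$ or $-1$ if $\varphi(p)$, $\varphi(q)$, $\varphi(r)$ are distinct and in anticlockwise or clockwise order respectively. Put $\varepsilon(T)=0$ if they are not distinct. This is independent of the lift.

\begin{ulemma}
We have
\begin{equation}\label{second}
\sum_{p\in P}k_p=\frac12\sum_T\varepsilon(T)\leq-\chi(V).
\end{equation}
\end{ulemma}

\begin{proof}
For each cusp $p$, choose a continuous lift $\alpha_p:\widetilde V\to\mathbb R$ of $\theta(\cdot,\varphi(p))$. For $\gamma\in\Gamma$, the difference $\alpha_{\gamma p}\circ\gamma-\alpha_p$ is a constant integer.

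Let $\langle x\rangle=x-\lfloor x\rfloor-\frac12$ for $x\notin\mathbb Z$, and $\langle x\rangle=0$ for $x\in\mathbb Z$. This function is odd and has period one. The function $\alpha_q-\alpha_p$ is always an integer if $\varphi(p)=\varphi(q)$, and is never an integer otherwise. So
$$c_{pq}=\alpha_q-\alpha_p-\langle\alpha_q-\alpha_p\rangle$$
is a constant, and $c_{qp}=-c_{pq}$. For a triangle $T$ as above, the fractional parts of $\alpha_q-\alpha_p$, $\alpha_r-\alpha_q$ and $\alpha_p-\alpha_r$ add up to $1$ if $\varepsilon(T)=1$, and to $2$ if $\varepsilon(T)=-1$. So in these cases, and trivially when $\varepsilon(T)=0$,
$$c_{pq}+c_{qr}+c_{rp}=\tfrac12\varepsilon(T).$$

Remove small horodiscs, equivariantly, so that the triangles become hexagons. Let $x_{pq}$ be the point where the edge $pq$ meets the horocycle at $p$, and define
$$b_{pq}=\alpha_p(x_{pq})-\alpha_q(x_{qp})+c_{pq}.$$
This is unchanged if an integer is added to $\alpha_p$ or to $\alpha_q$. So it depends only on the oriented edge in $V$. Also, $b_{qp}=-b_{pq}$.

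Go anticlockwise round the hexagon of $T$. On each of its three horocyclic sides, take the change in the function $\alpha$ which belongs to that cusp. The total is
\begin{multline*}
\bigl(\alpha_q(x_{qr})-\alpha_q(x_{qp})\bigr)+\bigl(\alpha_r(x_{rp})-\alpha_r(x_{rq})\bigr)+\bigl(\alpha_p(x_{pq})-\alpha_p(x_{pr})\bigr)\\
=b_{pq}+b_{qr}+b_{rp}-\tfrac12\varepsilon(T).
\end{multline*}
Now sum over $T$. Each edge occurs once with each orientation, so the terms $b$ cancel. The horocyclic sides fit together to go once clockwise round each puncture. So, by \ref{4.1}, the left sides add up to $-\sum k_p$.
\end{proof}

\subsection{Proof of parts 1 and 2 of the Main Theorem}\label{4.3}

By (\ref{first}) and (\ref{second}), both inequalities are equalities. Equality in (\ref{first}) forces $\ord_p\omega=k_p-1$ for every $p$. This is part 2.

Equality in (\ref{second}) means that $\varepsilon(T)=1$ for every $T$. We claim that $\varphi$ is then injective and preserves cyclic order. Any finite set of cusps is contained in the vertex set of a polygon in $\widetilde V$ made of finitely many triangles. We use induction on the number of triangles. Let $p$ and $q$ be consecutive vertices of a polygon, in anticlockwise order, and attach the triangle $(p,r,q)$. Since this triangle has $\varepsilon=1$, the point $\varphi(r)$ lies in the open anticlockwise arc from $\varphi(p)$ to $\varphi(q)$. By the inductive hypothesis, this arc contains the image of no earlier vertex. This proves the claim.

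Lift both circles to $\mathbb R$, and lift $\varphi$ to a strictly increasing map $\tilde\varphi$ which commutes with translation by $1$. The formula
$$\widetilde\Psi(\xi)=\sup\{p:\tilde\varphi(p)\leq\xi\}$$
defines a monotone map $\Psi:S\to\partial\widetilde V$ of degree one, with $\Psi\circ\varphi$ the identity. The image is dense, so $\Psi$ is continuous.

There is only one monotone map of degree one with $\Psi\circ\varphi$ the identity. For any such map sends the arc from $\varphi(p)$ to $\varphi(q)$ into the arc from $p$ to $q$, and pairs of cusps separate points of $\partial\widetilde V$. Applying this to $\gamma\circ\Psi\circ\gamma^{-1}$, we see that $\Psi$ is equivariant. Conversely, any equivariant map sends $\varphi(p)$ to a point fixed by the stabiliser of $p$, and this point must be $p$. So $\Psi$ is unique, as stated.

Finally, suppose that $\gamma\in\Gamma$ has trivial monodromy. Then it acts trivially on $S$, and hence on $\Psi(S)=\partial\widetilde V$. So $\gamma=1$. By \ref{2.3}, $\Omega=\widetilde V$. This completes part 1. \qed

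\subsection{Persistent paths}\label{4.4}

Here is one immediate consequence. It applies, for instance, to a parapuzzle piece on which $v$ stays in a continuously moving puzzle piece, provided that this is a Jordan domain in $\Cb\setminus Z$ with a given point of $Z$ on its boundary.

\begin{ucorollary}
Let $W\subset V$ be connected and open. Suppose that a homotopy class of paths from $v$ to $Z$ in $\Cb\setminus Z$ can be chosen continuously for $\lambda\in W$. Then the image of $\pi_1(W)$ in $\pi_1(V)$ is trivial or infinite cyclic. In particular $W$ is planar, whatever the genus of $V$.
\end{ucorollary}

\begin{proof}
The image fixes a point $\xi\in S$, and so it fixes $\Psi(\xi)$. In a torsion-free Fuchsian group, the stabiliser of a point of the circle is trivial or infinite cyclic. So $W$ lifts homeomorphically into a cover of $V$ which is topologically a disc or an annulus.
\end{proof}

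\section{Disjointness and critically finite maps}\label{s5}

\subsection{Teichm\"uller maps do not follow $v$}\label{5.1}

For $x\in T_Z$, let $X_x$ be the corresponding marked surface. In this section we regard $D$ as the universal cover of every $X_x$, by composing the covering $D\to X$ with the Teichm\"uller map $X\to X_x$. A point $\tau\in T_Y$ then determines a point $b(\tau)\in D$ over $v\in X_{\pi(\tau)}$. By Bers's theorem \cite{B},
$$(\pi,b):T_Y\to T_Z\times D$$
is a homeomorphism. A quasiconformal map $X_{\pi(\tau')}\to X_{\pi(\tau)}$ which respects the markings relative to $Z$ has a unique lift to $D$ which commutes with $\pi_1(X)$. This lift extends to $S$ as the identity. The map respects the markings relative to $Y$ exactly when the lift sends $b(\tau')$ to $b(\tau)$.

Let $H_{x,x'}:\overline D\to\overline D$ be this lift for the Teichm\"uller map $X_{x'}\to X_x$. It depends continuously on $(x,x')$, by the uniqueness of Teichm\"uller maps and the compactness of families of uniformly quasiconformal maps. The next lemma is a form of Thurston's rigidity argument \cite{DH}.

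\begin{ulemma}
If $\tau$ and $\tau'$ are distinct points of $\Def$, then
$$H_{\pi(\tau),\pi(\tau')}(b(\tau'))\neq b(\tau).$$
\end{ulemma}

\begin{proof}
Suppose that equality holds. Then $\pi(\tau)\neq\pi(\tau')$, because $(\pi,b)$ is injective. The Teichm\"uller map $h:X_{\pi(\tau')}\to X_{\pi(\tau)}$ has Beltrami coefficient $k\bar q/|q|$, with $k>0$ and $q\in Q(Z)$. By assumption it respects the markings relative to $Y$. So it lifts to a homeomorphism $h'$, with $h\circ f_{\tau'}=f_\tau\circ h'$, which takes the marking $\sigma(\tau')$ to the marking $\sigma(\tau)$. These markings are $\pi(\tau')$ and $\pi(\tau)$, and $h'$ has the same dilatation as $h$. By Teichm\"uller's uniqueness theorem, $h'=h$. So $f_{\tau'}^*q$ is a positive multiple of $q$. This contradicts \ref{2.2}.
\end{proof}

\subsection{Regular cusps}\label{5.2}

Let $p$ be a regular cusp of $\Omega$, with $v\to z$, and let $t$ be a coordinate at the puncture. The map to $M_Z$ extends over $t=0$. So, on a horodisc at $p$, the point $\pi(\lambda)\in T_Z$ is a single-valued function of $t$ which extends over $t=0$. Use the Teichm\"uller maps to transfer $v$ to $X$. The resulting point tends to $z$ as $t\to0$. It winds a positive number of times round $z$ when $t$ goes once round $0$.

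Hence $b(\lambda)$ converges to a parabolic point $\rho(p)$ over $z$. Also, the stabiliser of $p$ in $\Gamma$ acts on $S$ by parabolic elements of $\pi_1(X)$, whose only fixed point is $\rho(p)$. The fibre $\Psi^{-1}(p)$ is a point or a closed arc, and its endpoints are fixed by this stabiliser. So
$$\Psi^{-1}(p)=\{\rho(p)\}.$$
In particular $\rho$ is injective, and $\rho(p)\in\Lambda(\Omega)$.

The set $\Lambda(\Omega)$ is closed. It has no isolated points, because $\Psi$ is continuous. The closures of its complementary intervals are the nontrivial fibres of $\Psi$. If an open interval meets $\Lambda(\Omega)$, then its image under $\Psi$ has interior, and so contains a regular cusp. Thus the points $\rho(p)$ are dense in $\Lambda(\Omega)$.

\subsection{Proof of part 3 of the Main Theorem}\label{5.3}

Two pairs of points of $S$ are \emph{linked} if the four points are distinct and each pair separates the other.

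\begin{ulemma}
Let $\Omega_1$ and $\Omega_2$ be distinct components of $\Def$, each with a regular cusp. Then no pair in $\Lambda(\Omega_1)$ is linked with a pair in $\Lambda(\Omega_2)$.
\end{ulemma}

\begin{proof}
Suppose otherwise. Linking is an open condition, so by \ref{5.2} we can assume that the pairs are the images of pairs of regular cusps. For $i=1$, $2$, join these cusps by a path $\tau_i:(0,1)\to\Omega_i$ which is radial in the local coordinate at each end. By \ref{5.2}, the paths $x_i=\pi\circ\tau_i$ and $\beta_i=b\circ\tau_i$ extend continuously to $[0,1]$, with values in $T_Z$ and $\overline D$ respectively. Define
$$G(s,t)=H_{x_1(s),x_2(t)}(\beta_2(t))-\beta_1(s),\qquad(s,t)\in[0,1]^2.$$
By \ref{5.1}, $G$ has no zeros in the open square. On an open side of the square, one of the two terms is in $S$ and the other is in $D$. At a corner they are distinct points of $S$. So $G$ has no zeros at all, and its winding number round the boundary is zero.

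Let $l_i$ be the linear parametrisation of the Euclidean chord from $\beta_i(0)$ to $\beta_i(1)$. On the boundary of the square, move the two terms of $G$ linearly to $l_2(t)$ and $l_1(s)$. A term in $S$ does not move, since $H$ is the identity on $S$. A term in $D$ stays in $D$. So no zero is created, and $l_2(t)-l_1(s)$ has winding number zero. But the chords cross. So this is an invertible real affine map with a zero inside the square, and its winding number is $\pm1$.
\end{proof}

By the lemma, any two points of $\Lambda(\Omega_2)$ bound an open arc which is disjoint from $\Lambda(\Omega_1)$. The map $\Psi$ for $\Omega_1$ is constant on the closure of this arc. So it is constant on $\Lambda(\Omega_2)$. Together with \ref{5.2}, this proves part 3. \qed

\subsection{Proof of part 4 of the Main Theorem}\label{5.4}

Let $z$ be plain, and let $\xi\in\Lambda(\Omega)$ be a parabolic point over $z$. We have to show that $\xi=\rho(p)$ for a regular cusp $p$.

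Let $g_0\in\pi_1(X,v)\subset\Mod(Y)$ be a primitive parabolic element fixing $\xi$. It is conjugate to the element which pushes $v$ once round $z$ along a simple loop. So it is a Dehn twist about the boundary of a disc $\Delta$ with $\Delta\cap Y=\{v,z\}$. Put $g=g_0^{d!}$. Then $g$ lifts under $f$ to a product of powers of Dehn twists about the components of $f^{-1}(\partial\Delta)$. Since $z$ is plain, $\Delta$ contains at most one critical value, and $f^{-1}(\Delta)$ contains at most one point of $Z$. So each of these components bounds a disc with at most one point of $Z$, and the lift is trivial in $\Mod(Z)$. Therefore
$$\sigma\circ g=\sigma,\qquad\pi\circ g=\pi,$$
and $g$ is a covering transformation of $T_Y\to\mathcal H$. It follows that $g\Omega$ is a component of $\Def$ covering $V$, with $\Lambda(g\Omega)=g\Lambda(\Omega)$.

Choose a coordinate identifying $S$ with $\mathbb R\cup\{\infty\}$, so that $\xi=\infty$ and $g(a)=a+1$. Since $\xi$ is not isolated in $\Lambda(\Omega)$, there are real $a$, $a'\in\Lambda(\Omega)$ with $a'>a+1$. The pairs $\{a,a'\}$ and $\{a+1,a'+1\}$ are linked. By \ref{5.3}, we have $g\Omega=\Omega$. So $g$ is the monodromy of a nontrivial element $\gamma\in\Gamma$.

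If $\gamma$ were hyperbolic, each of the fibres of $\Psi$ over its two fixed points would contain a fixed point of $g$. So $\gamma$ is parabolic, and fixes a cusp $p$. Its image in $\pi_1(M_Z)$ is trivial. So every cross-ratio of points of $Z$ has winding number zero round the puncture, and has neither a zero nor a pole there. Hence $p$ is regular. The point $\rho(p)$ is fixed by $g$, so $\rho(p)=\xi$, as required.

It remains to prove convergence of the maps at a regular puncture with $v\to z$. Since $f_t$ is meromorphic in $t$, it is enough to work on one radius $[0,t_0]$. The points of $Y\setminus\{z\}$ stay distinct on this closed radius, and they include the critical values. Extend their motion to a continuous family of uniformly quasiconformal homeomorphisms $h_t$, with $h_{t_0}$ the identity. Lifting gives
$$h_t\circ f_{t_0}=\hat f_t\circ h_t',$$
where the homeomorphisms $h_t'$ and the degree $d$ rational maps $\hat f_t$ are continuous on $[0,t_0]$. For $t\neq0$ we have $f_t=\hat f_t\circ m_t$, for a continuous family of M\"obius transformations $m_t$.

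For $a\in Z$, the point $m_t(a)$ moves continuously in the fibre of $\hat f_t$ over $F(a)$, so it has a limit as $t\to0$. These limits are distinct. For if $F(a)\neq z$, then $m_t(a)$ moves with $h_t'$. If $F(a)=z$, then $a$ is the only point of $Z$ which $F$ maps into $\{z,v\}$. Since $Z$ contains $0$, $1$ and $\infty$, the transformations $m_t$ converge. So $f_t$ converges to a map of degree $d$. The limit of $Z$ is a finite invariant set for this map, and contains all its critical values. \qed

\subsection{Types III and IV in $V_n$}\label{5.5}

Let $n\geq3$, and normalise the maps in $V_n$ so that the critical cycle starts $0\mapsto\infty\mapsto1$. Let $v$ be the second critical value. For integers $m$, $\ell\geq0$, put
$$Z(f)=Z_m(f)\cup\{\text{periodic points of }f\text{ of period}\leq\ell\}.$$
Fix a component of the smooth curve $V_n$. Let $W$ be obtained from it by removing the maps for which $v\in Z(f)$, or for which $\#Z(f)$ is not maximal. By Thurston's rigidity theorem, only finitely many maps are removed. When $\ell=0$, the surface $W$ is a component of $V_{n,m}$. The group $\pi_1(W)$ may permute $Z$, but it still acts on the circle $S$ of $\Cb\setminus Z(f)$.

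\begin{ucorollary}
There is a unique continuous monotone $\pi_1(W)$-equivariant map $\Psi:S\to\partial\widetilde W$ of degree one. The group $\pi_1(W)$ injects into the mapping class group of $(\Cb,Z(f),v)$.

Suppose that the component contains a type III centre of preperiod $m$ or a type IV centre of period $\leq\ell$. Let $\Lambda$ be the set where $\Psi$ is not locally constant. Then $\rho$ gives bijections
\begin{itemize}
\item from the type III centres of preperiod $m$ in the component to the $\pi_1(W)$-orbits of parabolic points in $\Lambda$ over $Z_m\setminus Z_{m-1}$, when $m\geq1$;
\item from the type IV centres of period $\leq\ell$ in the component to the $\pi_1(W)$-orbits of parabolic points in $\Lambda$ over $Z\setminus Z_m$.
\end{itemize}
\end{ucorollary}

For $V_3$ the hypothesis holds whenever $\ell\geq1$, because $V_3$ contains polynomials.

\begin{proof}
Let $W'\to W$ be the finite Galois covering on which the points of $Z(f)$ are labelled. It is an open subset of a parameter curve $V$. At every point of $V$, the point $0$ is critical of period $n$. The labelled points are distinct elements of $Z(f)$, so they make up all of $Z(f)$, and $v$ is not among them. So $V=W'$. The Main Theorem gives $\Psi$ for $\pi_1(W')$. Since this subgroup is normal in $\pi_1(W)$ and $\Psi$ is unique, $\Psi$ is equivariant for $\pi_1(W)$. Injectivity follows as in \ref{4.3}.

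The points of $Z_m\setminus Z_{m-1}$ and of $Z\setminus Z_m$ are plain. At any centre named in the statement, the map is hyperbolic and no two points of $Z_m$ collide. So $\#Z(f)$ is maximal there, and the centre is a regular puncture. Conversely, by part 4, a regular puncture at which $v$ tends to one of these plain points is a quadratic map, and it is a centre of the corresponding type. Now part 4 gives the bijections.
\end{proof}

\section{Two free critical values}\label{s6}

\subsection{The example}\label{6.1}

Consider the maps
$$f(\zeta)=\kappa\,\frac{\zeta(\zeta-s)}{\zeta-1},\qquad s=1-r^2.$$
The set $Z=\{0,1,\infty,s\}$ is invariant. The critical points are $1\pm r$, and the critical values are $v_\pm=\kappa(1\pm r)^2$. Fix $\kappa$ and $r$ so that $Y=Z\cup\{v_+,v_-\}$ has six points.

\begin{utheorem}
The two-dimensional deformation space $\Def\subset T_Y$ of $f$ is connected, and $H_1(\Def,\mathbb Z)$ has infinite rank.
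\end{utheorem}

\subsection{Coordinates}\label{6.2}

Put $Y'=\{0,\infty,v_+,v_-\}$ and $t=v_+/v_-$. Since $Z=f^{-1}(\{0,\infty\})$, the pullback $\sigma$ is the forgetful map $T_Y\to T_{Y'}$ followed by a map $\sigma_0:T_{Y'}\to T_Z$. Identify both $T_Z$ and $T_{Y'}$ with the upper half-plane $\HH$, with coordinates $x$ and $y$. We do this so that $s=s(x)$ and $t=t(y)$ are the same universal covering of $\C\setminus\{0,1\}$, with group $\Gamma(2)\subset\mathrm{PSL}_2(\mathbb R)$.

The maps
$$r\mapsto s=1-r^2,\qquad r\mapsto t=\left(\frac{1+r}{1-r}\right)^2$$
are both unbranched coverings from $\C\setminus\{0,\pm1\}$ to $\C\setminus\{0,1\}$. The map $\sigma_0$ is a lift of this correspondence. So $\sigma_0\in\mathrm{PSL}_2(\mathbb R)$, and it is not the identity.

Write $w=v_-$, and let
$$E=\{(x,y,w)\in\HH\times\HH\times\C:w\neq0,\ 1,\ s,\ 1/t,\ s/t\},$$
$$E'=E\cap\{x=\sigma_0(y)\}.$$
Both are connected. The space $E$ covers $M_Y$, so its universal cover is the contractible space $T_Y$. The space $\Def$ is the preimage of $E'$ in $T_Y$.

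\subsection{Proof of the theorem}\label{6.3}

The projection $E\to\HH\times\HH$ is a fibre bundle over the set where $s\neq t$ and $st\neq1$. Any loop in $E$ can be moved into this bundle. The projection has a continuous section over all of $\HH\times\HH$, given by taking $w$ large and positive. Loops in this section are null-homotopic in $E$. So $\pi_1(E)$ is generated by the loops in any one fibre of the bundle. Since $E'$ contains such a fibre, $\pi_1(E')\to\pi_1(E)$ is surjective. Hence $\Def$ is connected.

The covering $\Def\to E'$ has group $G=\pi_1(E)$, and $H_2(G)=H_2(E)$. The exact sequence of low-degree terms for this covering includes
$$H_2(E')\to H_2(E)\to H_1(\Def)_G.$$
So it is enough to show that the cokernel of the first map has infinite rank.

In $K=\HH\times\HH\times\C$, let $A=\{w=1\}$ and $B=\{w=s/t\}$. The space $K\setminus A$ is homotopy equivalent to a circle. So the Thom isomorphism and the exact sequence of the pair give
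\begin{equation}\label{tube}
H_2(K\setminus(A\cup B))\cong H_1(B\setminus A).
\end{equation}
Here $B\setminus A$ is the complement in $\HH\times\HH$ of the disjoint curves $\{x=g(y)\}$, for $g\in\Gamma(2)$. The winding number of $x-g(y)$ is a homomorphism on $H_1(B\setminus A)$. Through (\ref{tube}) it gives a homomorphism $\nu_g:H_2(E)\to\mathbb Z$.

Take a small torus round the transverse intersection $A\cap B$, at a point with $x=g(y)$. It lies in $E$. On this torus, $\nu_g=\pm1$, and $\nu_{g'}=0$ for $g'\neq g$.

Now suppose that $g^{-1}\sigma_0$ has no fixed point in $\HH$. The slice $K'=\{x=\sigma_0(y)\}$ is transverse to $B$, and $K'\setminus A$ is again homotopy equivalent to a circle. So (\ref{tube}) also holds in $K'$, compatibly with inclusion. On $K'$ the function $x-g(y)$ is $\sigma_0(y)-g(y)$. This has no zeros in $\HH$, so it has a logarithm. Hence $\nu_g$ vanishes on the image of $H_2(E')$.

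There are infinitely many such $g$. For the unipotent elements of $\Gamma(2)$ have the form $I+n$, where the nilpotent matrices $n$ span the space of matrices of trace zero. Since $\sigma_0$ is not scalar, one of them has $\operatorname{tr}(n\sigma_0)\neq0$. Then $(I+jn)\sigma_0$ is hyperbolic for all large integers $j$. The tori belonging to these $g$ are linearly independent in the cokernel. \qed

\section{Open Questions}\label{s7}

Part 4 of the Main Theorem says that, for plain $z$, a parabolic point over $z$ which is a limit of realised points of $\Lambda(\Omega)$ is itself realised. It does not give a finite test for membership of $\Lambda(\Omega)$. For $V_{n,m}$ there is such a test, in terms of Levy cycles \cite{R2,R3}.

\medskip
\emph{Question 1.} In general, which invariant multicurves or laminations correspond to the nontrivial fibres of $\Psi$? Do the convex hulls of the sets $\Lambda(\Omega)$ lead to a Topographer's View in every degree?
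\medskip

The constant in \ref{3.1} grows with $\#Z$, and this does no harm in the present paper. The questions in \cite[Chapter 9]{R3} about continuity of the model concern the limit in which $Z$ becomes infinite.

\medskip
\emph{Question 2.} On which parts of $V_n$ is the metric $|\omega|/\delta$ comparable to the hyperbolic metric of $V_{n,m}$, away from the cusps and uniformly in $m$?
\medskip

The homology in Section \ref{s6} comes from collisions of the two critical values with $Z$ which can happen simultaneously for branched coverings, but not for rational maps. These branched coverings have Euclidean orbifolds.

\medskip
\emph{Question 3.} Does the same phenomenon occur for obstructed matings? Is there a combinatorial criterion for a component of a higher-dimensional deformation space to be contractible?

\end{document}
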